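# The most negative truncations of $L(1,\chi)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Granville and Soundararajan asked how negative $\sum_{n\le x}f(n)/n$ can be for a completely multiplicative $f:\mathbb N\to[-1,1]$. We prove that the minimum is
$$-\frac{1}{\log x}\exp\big((\kappa+o(1))(\log\log x)^{2/3}\big),$$
where $\kappa>0$ is given by an explicit extremal problem. We prove the same for quadratic characters, with a constant defined in terms of $\zeta(s)$ alone. This improves both of the best known bounds and settles the problem, posed by Klurman and Mangerel, of finding the optimal power of $\log x$.

## 1. Introduction

Let $\mathcal F$ be the set of completely multiplicative functions $f:\mathbb N\to[-1,1]$. Let $\mathcal F_0$ and $\mathcal F_1$ consist of those with values in $\{0,\pm1\}$ and $\{\pm1\}$, respectively. Put
$$S_f(x)=\sum_{n\le x}\frac{f(n)}n,\qquad \delta(x)=\min_{f\in\mathcal F}S_f(x),\qquad \delta_i(x)=\min_{f\in\mathcal F_i}S_f(x).$$
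By quadratic reciprocity, $\delta_0(x)$ is the least truncation at $x$ of $L(1,\chi)$ over all quadratic characters $\chi$.

### Previous results

Turán observed that positivity of $S_\lambda$, where $\lambda$ is the Liouville function, would imply the Riemann hypothesis. Haselgrove [H] proved that $S_\lambda$ takes negative values. Granville and Soundararajan [GS] showed that, for large $x$,
$$-(\log\log x)^{-3/5}\le\delta(x)\le\delta_0(x)\le\delta_1(x)\le-\frac c{\log x},$$
and asked for the asymptotic behaviour of these quantities. Kerr and Klurman [KK] replaced $3/5$ by $1-\varepsilon$. Klurman and Mangerel [KM] then obtained a power of $\log x$. To my knowledge, the best bounds so far are
$$-\frac{C}{(\log x)^{1-2/\pi}}\le\delta(x)\le-\frac c{\log x}.$$

Determining the optimal exponent is posed as an open problem in [KM, §2.1]. That paper also proves
$$S_f(x)\ge-\frac{C}{\log x}\exp\Big(C(\log\log x)^{2/3}\big(V\log(V\log\log x)\big)^{1/3}\Big)$$
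for those $f\in\mathcal F_1$ satisfying $\sum_{x^{1/V}<p\le x,\ f(p)=1}1/p\ge1+\varepsilon$, where $V\ge V_0(\varepsilon)$.

### New results

**Theorem 1.** *There are constants $\kappa\ge\kappa_1>0$, defined in (1.1), such that as $x\to\infty$,*
$$\delta(x)=-\frac{\exp\big((\kappa+o(1))(\log\log x)^{2/3}\big)}{\log x},$$
$$\delta_i(x)=-\frac{\exp\big((\kappa_1+o(1))(\log\log x)^{2/3}\big)}{\log x}\qquad(i=0,1).$$

The extremal functions depend on $x$. For a single function the answer is slightly different.

**Theorem 2.** (a) *For each $f\in\mathcal F$ and $\varepsilon>0$, we have $S_f(x)\ge-\exp(\varepsilon(\log\log x)^{2/3})/\log x$ for all large $x$.*

(b) *For any positive function $\varepsilon(x)\to0$, there is $f\in\mathcal F_1$ such that $S_f(x)\le-\exp(\varepsilon(x)(\log\log x)^{2/3})/\log x$ for arbitrarily large $x$.*

To define the constants, let $\mathcal F^\circ$ be the set of $f\in\mathcal F$ with $f(p)=-1$ for all but finitely many primes. For such $f$, the function $F(s)=\sum f(n)n^{-s}$ has a simple zero at $s=1$. Write $e(\theta)=e^{2\pi i\theta}$, and set $c_f(0)=1$ and
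$$c_f(t)=\frac{F(1+it)}{itF'(1)},\qquad W_{f,t,v}(\theta)=\sum_{m\in\mathbb Z}c_f(mt)e^{-2\pi^2m^2v}e(m\theta),$$
$$v(f)=\inf\{v>0:\ W_{f,t,v}(\theta)\ge0\text{ for all }t>0\text{ and all }\theta\}.$$
Thus $v(f)$ is the least amount of Gaussian smoothing that makes every periodisation of $u\mapsto S_f(e^u)$ nonnegative. The constants are
$$\kappa_1=(48\,v(\lambda))^{1/3},\qquad \kappa=\Big(48\sup_{f\in\mathcal F^\circ}v(f)\Big)^{1/3}.\tag{1.1}$$
Here $c_\lambda(t)=\zeta(2+2it)/(it\,\zeta(2)\zeta(1+it))$. I do not evaluate these constants numerically, and I do not know whether they are equal.

### Method

The construction adapts Mangerel's disproof of Goldmakher's conjecture [M]. He takes $f(p)$ to be a periodic function of $\log p$ so that $\zeta(s)F(s)$ has a peak away from the real axis. He detects this peak by an integral over all scales, and then patches scales together.

For real $f$ we have $1*f\ge0$, so no peak can exceed the central one. We instead create a whole arithmetic progression of peaks comparable to it, with Gaussian relative heights. Together they force negative values. A choice of signs at large primes, as in [GS], then transfers these values to the prescribed point $x$. Functions at squared pretentious distance $\asymp(\log\log x)^{2/3}$ from $\lambda$ already occur in [KM], as examples with small $|S_f(x)|$.

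For the matching bound, we estimate the integral of the negative part of $S_f(e^u)$. Section 5 shows that this part is relatively tiny once $\sum(1+f(p))/p$ passes a critical value. Section 6 shows that larger primes cannot then increase it much.

Besides standard probability inequalities, we use the prime number theorem with its classical error term, Haselgrove's theorem, and a sumset theorem of Lev stated in Section 6.

## 2. Preliminaries

Throughout, $x$ is large and
$$X=\log x,\qquad L=\log\log x,\qquad \ell_f(u)=S_f(e^u).$$
We write $H^\pm=\max(\pm H,0)$, and $\|\cdot\|$ denotes the $L^1$ or total variation norm. The unit mass at $y$ is $\Delta_y$. Convolution of functions and measures on $\mathbb R$ or $\mathbb T=\mathbb R/\mathbb Z$ is additive, and $e^{*w}=\sum_{k\ge0}w^{*k}/k!$. We often use the inequality
$$\|(H*\nu)^-\|\le\|H^-\|\,\|\nu\|\qquad(\nu\ge0).$$
The function $\vartheta_v(\theta)=\sum_m e^{-2\pi^2m^2v}e(m\theta)$ is the Gaussian of variance $v$ wrapped onto $\mathbb T$. It is strictly positive.

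For the Möbius function, the prime number theorem gives $\ell_\mu(u)\ll e^{-c\sqrt u}$ and $\int\ell_\mu=1$. For $0<|y|\le1$ we also have $\|\ell_\mu-\ell_\mu(\cdot-y)\|\ll|y|^{1/2}$. To see this, sum the jumps for $u\le|y|^{-1/2}$ and use the decay beyond that point.

Let $f\in\mathcal F^\circ$ and $g(n)=\sum_{d\mid n}f(d)\ge0$. Then
$$G(s)=\sum_n\frac{g(n)}{n^s}=\zeta(2s)\prod_p\frac{1+p^{-s}}{1-f(p)p^{-s}}.$$
Put $G_f=G(1)=F'(1)\ge1$ and $K_f=\ell_f/G_f$. Then
$$K_f=\ell_\mu*\nu_f,\qquad \nu_f=G_f^{-1}\sum_n\frac{g(n)}n\Delta_{\log n},\tag{2.1}$$
and $\nu_f$ is a probability measure. Hence, uniformly in $f$,
$$\int K_f=1,\qquad\|K_f\|\ll1,\qquad\|K_f-K_f(\cdot-y)\|\ll|y|^{1/2}.\tag{2.2}$$

Suppose that $f(p)=-1$ for $p>e^Y$, where $Y\ge4$. Then $G(1-1/Y)\le Y^{O(1)}$. Splitting (2.1) at $n=e^{u/2}$ gives
$$G_f\le Y^{O(1)},\qquad \ell_f(u)\ll Y^{O(1)}\big(e^{-c\sqrt u}+e^{-u/(2Y)}\big).\tag{2.3}$$

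Finally, $c_f(t)=\int K_f(u)e^{-itu}du$, so
$$W_{f,2\pi/P,v}(\theta)=\int K_f(u)\,\vartheta_v(\theta-u/P)\,du.\tag{2.4}$$

**Lemma 3.** *Let $f\in\mathcal F^\circ$.*

(a) *If $v(f)\le v<v_1$, then $W_{f,t,v_1}\ge c(v,v_1)>0$ for all $t>0$.*

(b) *If $\int K_f(u)\phi(u/P)du<0$ for some $P>0$ and some continuous $\phi\ge0$ on $\mathbb T$, then $v(f)>0$.*

(c) *We have $v(\lambda)>0$ and $v(f)\ll1$. If $f\in\mathcal F_0$, then $v(f)\le v(\lambda)$.*

*Proof.* We have $W_{f,t,v+v'}=W_{f,t,v}*\vartheta_{v'}$ and $\int_{\mathbb T}W_{f,t,v}=1$. So nonnegativity persists as $v$ increases, and (a) holds with $c=\min\vartheta_{(v_1-v)/2}$.

By (2.4), the integral in (b) is the limit of $\int_{\mathbb T}W_{f,2\pi/P,v}\,\phi$ as $v\to0$. This proves (b).

By Haselgrove's theorem, $K_\lambda<0$ on an interval. Periodising a bump on that interval with a large period and applying (b) gives $v(\lambda)>0$. Since $c_f(t)\ll1$, we have $v(f)\ll1$. If $f\in\mathcal F_0$, each factor $(1+p^{-s})/(1-f(p)p^{-s})$ has nonnegative coefficients. So $K_f$ is $K_\lambda$ convolved with a probability measure, and $v(f)\le v(\lambda)$. ∎

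**Lemma 4.** *Uniformly for $f\in\mathcal F$,*
$$\ell_f^-(X)\ll\frac1X\Big(1+\int_0^X\ell_f^-\Big).$$

*Proof.* Let $b(u)=\sum_{n\le e^u}b_n$ with $|b_n|\le1/n$. Both $\ell_f$ and $\ell_f^-$ have this form. From $\sum_{d\le e^u}\Lambda(d)/d=u-\gamma+O(e^{-c\sqrt u})$ we get
$$\sum_{d\le x}\frac{\Lambda(d)}d\,b(X-\log d)=\sum_{n\le x}b_n(X-\log n-\gamma)+O(1)=\int_0^Xb-\gamma b(X)+O(1).\tag{2.5}$$
Take $b=\ell_f$ and add the identity
$$\sum_{d\le x}\frac{\Lambda(d)f(d)}d\,\ell_f(X-\log d)=\sum_{n\le x}\frac{f(n)\log n}n.$$
This gives
$$(X-\gamma)\ell_f(X)=\sum_{d\le x}\frac{\Lambda(d)(1+f(d))}d\,\ell_f(X-\log d)+O(1).$$
Now use $0\le1+f(d)\le2$ and apply (2.5) with $b=\ell_f^-$. ∎

## 3. The construction

**Proposition 5.** *Fix $f_0\in\mathcal F^\circ$ and $0<v<v(f_0)$. For every large $x$ there is $f\in\mathcal F^\circ$, obtained from $f_0$ by changing $-1$ to $+1$ at some primes in $(L,x]$, such that $v(f)>0$ and*
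$$S_f(x)\le-X^{-1}\exp\big(((48v)^{1/3}+o(1))L^{2/3}\big).$$

*Proof.* Fix $t=2\pi/P$ such that $W=W_{f_0,t,v}$ takes a negative value. Using a translated Fejér kernel, fix a trigonometric polynomial $\phi\ge0$ with $\int_{\mathbb T}W\phi<0$.

*Creating the peaks.* Put $\alpha=(6v/L)^{1/3}$. Let $\mathcal P$ be the set of primes with $|(\log p)/P-k|\le\alpha/2$ for some integer $k\in[L,X/L^2]$. Define $f_1(p)=1$ on $\mathcal P$ and $f_1(p)=f_0(p)$ elsewhere.

Over this range of $k$, put $L'=\sum_k1/k\sim L$. For each fixed integer $m$, the prime number theorem gives
$$\sum_{p\in\mathcal P}\frac2{p^{1+imt}}=2\sum_k\int_{-\alpha/2}^{\alpha/2}\frac{e(-my)}{k+y}\,dy+o(1)=2\alpha L'-\frac{\pi^2m^2\alpha^3L'}3+o(1).$$
The right side is $2\alpha L'-2\pi^2m^2v+o(1)$. Changing the sign at $p$ multiplies $F(s)$ by $\exp(2p^{-s}+O(p^{-2}))$ on the line $\Re s=1$. Therefore
$$G_{f_1}=\exp\big(((48v)^{1/3}+o(1))L^{2/3}\big),\qquad c_{f_1}(mt)\to c_{f_0}(mt)e^{-2\pi^2m^2v}.$$

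*Detecting the peaks.* It follows that
$$\int K_{f_1}(u)\phi(u/P)\,du=\sum_m\hat\phi(-m)c_{f_1}(mt)\longrightarrow\int_{\mathbb T}W\phi<0.\tag{3.1}$$
Hence $\|\ell_{f_1}^-\|\gg G_{f_1}$. Put $U=X/\sqrt L$. By (2.3) with $Y=2PX/L^2$, we have $|\ell_{f_1}(X)|+\int_U^\infty|\ell_{f_1}|\le1/X$. So $\int_0^U\ell_{f_1}^-\gg G_{f_1}$.

*Moving to the point $x$.* Obtain $f$ from $f_1$ by setting $f(p)=1$ for those $p\in(xe^{-U},x]$ with $\ell_{f_1}(X-\log p)<0$. These primes exceed $\sqrt x$, so
$$S_f(x)=\ell_{f_1}(X)-2\sum_{xe^{-U}<p\le x}\frac{\ell^-_{f_1}(X-\log p)}p.$$
Exchanging summations as in (2.5) gives
$$\sum_{xe^{-U}<p\le x}\frac{\log p}p\,\ell_{f_1}^-(X-\log p)=\int_0^U\ell_{f_1}^-+o(1).$$
Since $\log p\le X$, we obtain $S_f(x)\le-cG_{f_1}/X$.

The primes changed in this last step have $\sum1/p=o(1)$. So (3.1) also holds for $f$, and $v(f)>0$ by Lemma 3(b). ∎

## 4. The matching bound, and deduction of the theorems

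For $f\in\mathcal F$, let $f_z\in\mathcal F^\circ$ agree with $f$ at primes $p\le z$ and equal $-1$ at all other primes. Sections 5–7 prove the following.

**Proposition 6.** *Fix $v>0$ and $\kappa'>(48v)^{1/3}$. Let $x$ be large in terms of these, and put $z=\exp(L^3)$. Uniformly for $f\in\mathcal F$ with $v(f_z)\le v$,*
$$S_f(x)\ge-X^{-1}\exp\big(\kappa'L^{2/3}+O(L^{0.65})\big).$$

*Proof of Theorem 1.* Lemma 3(c) gives $0<\kappa_1\le\kappa<\infty$. For $\delta_0$ and $\delta_1$, apply Proposition 5 with $f_0=\lambda$ and $v$ close to $v(\lambda)$. Then apply Proposition 6 with $v=v(\lambda)$, as Lemma 3(c) permits. For $\delta$, apply Proposition 5 with $v(f_0)$ close to the supremum in (1.1), and Proposition 6 with $v$ equal to that supremum. ∎

*Proof of Theorem 2.* (b) Start with $\lambda$ and apply Proposition 5 repeatedly. This is possible because each output has $v(f)>0$. Choose the successive points $x_k$ so large that $\log\log x_{k+1}>x_k$ and that the bound obtained at $x_k$ is stronger than the required one. Later steps do not change the values at primes up to $x_k$, so the limiting function works.

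(a) Put $M_f(x)=\sum_{p\le x}(1+f(p))/p$. We have $\int_0^X|\ell_f|\ll G_{f_x}\ll e^{M_f(x)}$. If $M_f(x)=o(L^{2/3})$, then Lemma 4 finishes the proof.

Otherwise, we claim that for every $t>0$,
$$\psi_z(t):=\sum_{p\le z}\frac{(1+f(p))(1-\cos(t\log p))}p\longrightarrow\infty\qquad(z\to\infty).$$
Suppose instead that this series converges for some $t$, and fix $\eta>0$. The primes with $t\log p$ within $\eta L^{-1/3}$ of $2\pi\mathbb Z$ contribute $O(\eta L^{2/3})+O_t(1)$ to $M_f(x)$, by the prime number theorem. The other primes contribute $o(L^{2/3})$, by convergence of the series. So $M_f(x)=o(L^{2/3})$, a contradiction.

By (2.1),
$$|c_{f_z}(t)|\ll e^{-\psi_z(t)}\Big|\int\ell_\mu(u)e^{-itu}du\Big|.$$
Dini's theorem and the Riemann–Lebesgue lemma show that $c_{f_z}(t)\to0$ uniformly on $|t|\ge t_0$, for each $t_0>0$.

Now fix $v>0$. As $t\to0$, the integral $\int\ell_\mu(u)\vartheta_v(\theta-tu/2\pi)du$ tends uniformly to $\vartheta_v(\theta)>0$. By (2.1), $W_{f_z,t,v}\ge0$ for all $z$ and all $t\le t_0(v)$. For $t\ge t_0(v)$ we have $W_{f_z,t,v}=1+o(1)$ uniformly as $z\to\infty$. Thus $v(f_z)\to0$, and Proposition 6 applies with arbitrarily small $\kappa'$. ∎

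From now on we assume the hypotheses of Proposition 6 and write
$$K=K_{f_z},\qquad M=\kappa'L^{2/3}.$$
Constants may depend on $v$ and $\kappa'$. By (2.3),
$$\int_{L^5}^\infty|K|\le e^{-L^2/3}.\tag{4.1}$$

## 5. Above the critical mass the negative part is small

The first lemma finds a Gaussian factor of the optimal variance in any long convolution on the circle. The use of sumsets of sets of large Fourier coefficients goes back to Halász [Ha].

**Lemma 7.** *Fix $A>0$ and $v_2>v_1>0$. Let $\rho_1,\dots,\rho_k$ be probability densities on $\mathbb T$ with $\rho_i\le1/\alpha_i$, where*
$$0<\alpha_i\le A/\sqrt k,\qquad\frac1{12}\sum_i\alpha_i^2\ge v_2.$$
*Then there are an integer $q\ge1$ and a probability measure $\omega$ on $\mathbb T$ such that, uniformly as $k\to\infty$,*
$$(\rho_1*\dots*\rho_k)(\theta)=(\vartheta_{v_1}*\omega)(q\theta)+o(1).$$

*Proof.* Let $\rho$ denote the convolution, and put
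$$\psi(m)=\sum_i(1-|\hat\rho_i(m)|^2),\qquad D=\log^2k,\qquad E=\{m\in\mathbb Z:\psi(m)\le D\}.$$
Let $Y_i,Y_i'$ be independent with density $\rho_i$. Since $2\psi(m)=\sum_i\mathbb E|1-e(m(Y_i-Y_i'))|^2$, the function $\sqrt\psi$ is even and subadditive.

The set $J=\{i:\alpha_i^2\ge6v_2/k\}$ has size $\gg k$. For $i\in J$, Parseval gives $\sum_m|\hat\rho_i(m)|^2\ll\sqrt k$. Applying Cauchy–Schwarz to two factors from $J$, we get
$$\sum_{m\notin E}|\hat\rho(m)|\ll\sqrt k\,e^{-D/2}=o(1).\tag{5.1}$$
If $E=\{0\}$, take $\omega$ to be Haar measure. Assume from now on that $E\ne\{0\}$.

*The structure of $E$.* Summing Parseval over $J$ shows that only $O(\sqrt k)$ integers satisfy $\psi(m)\le|J|/2$. With $s=\lfloor\sqrt{|J|/(8D)}\rfloor$, the $2s$-fold sumset of $E$ therefore has size $O(\sqrt k)$.

Put $q=\gcd E$ and $n=\max(E/q)$. The set $E/q$ contains $0$ and generates $\mathbb Z/n\mathbb Z$. So its $s$-fold sumset meets at least $\min(s,n)$ classes modulo $n$. Adding $0,n,\dots,sn$ shows that $s\min(s,n)\ll\sqrt k$. Hence $n\ll\sqrt D$, and in particular $E\subset q\cdot[-D,D]$.

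Some sum of $n$ elements of $E/q$ is congruent to $1$ modulo $n$, and this sum has absolute value at most $n^2$. Since $\pm n\in E/q$, the number $1$ is a sum of at most $2n+1$ elements of $E/q$. Therefore $\psi(q)\ll D^2$.

*The Gaussian factor.* Write $qY_i=c_i+Z_i$ modulo $1$, where $|Z_i|\le1/2$ and $c_i$ is chosen so that $\mathbb E\,e(Z_i)\ge0$. The density of $Z_i$ is at most $1/\alpha_i$. Also $1-|\hat\rho_i(q)|\ge8\,\mathbb EZ_i^2$, so $\sum_i\mathbb EZ_i^2\ll D^2$.

Call $i$ *typical* if $\mathbb EZ_i^2\le k^{-1/2}$. The other indices number $O(D^2\sqrt k)$, so they contribute $o(1)$ to $\sum\alpha_i^2$.

For typical $i$, the event $|Z_i|\le k^{-1/6}$ has probability at least $1-k^{-1/6}$. Let $b_i$ and $\sigma_i^2$ be the mean and variance of $Z_i$ conditioned on this event. A density bounded by $1/a$ has variance at least $a^2/12$. Hence
$$(1-k^{-1/6})^2\alpha_i^2/12\le\sigma_i^2\le2\,\mathbb EZ_i^2.$$
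Let $\omega_i$ be the law of $qY_i$ after $Z_i$ is replaced by $b_i$ on this event. For $|m|\le D$, Taylor expansion gives
$$\hat\rho_i(qm)=\hat\omega_i(m)e^{-2\pi^2m^2\sigma_i^2}+O(D^4k^{-1/6}\sigma_i^2).$$
For the other indices, put $\sigma_i=0$ and let $\omega_i$ be the law of $qY_i$.

For large $k$ we have $V:=\sum\sigma_i^2>v_1$. Put $\omega=\vartheta_{V-v_1}*\omega_1*\dots*\omega_k$. Multiplying the estimates above gives
$$\hat\rho(qm)=\hat\omega(m)e^{-2\pi^2m^2v_1}+O(D^6k^{-1/6})\qquad(|m|\le D).$$
The lemma follows from this, (5.1) and Fourier inversion. ∎

**Proposition 8.** *Let $w$ be supported in $[e^{\sqrt L},X]$, with $0\le w(u)\le2/u$ and $\|w\|=M$. Then*
$$\|(K*e^{*w})^-\|\le e^{M-\sqrt L}.$$

*Proof.* Put $\bar w=w/M$ and $\alpha=M/(2L)\asymp L^{-1/3}$.

Given $1\le B\le\exp(L^{0.45})$, choose a random block $I=[iB,(i+1)B)$ with probability $\int_I\bar w$. Only indices $2\le i\le X/B$ occur. Let $p_I$ be the density $\bar w$ conditioned on $I$, and put $a(I)=(i/2)\int_Iw$. Then
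$$\bar w=\mathbb E\,p_I,\qquad p_I\le\frac1{a(I)B},\qquad\mathbb E\,\frac1{a(I)}\le\frac1M\sum_{2\le i\le X/B}\frac2i\le\frac1\alpha.\tag{5.2}$$

*Step 1: an almost period.* We use the classical large-spectrum argument of Bogolyubov. Take $B=\exp(L^{0.45})$ and put
$$\Psi(\xi)=\mathbb E\Big|\int p_I(u)e(-\xi u)du\Big|^2.$$
Then $|\Psi'|\le2\pi B$, and $\int\Psi\le1/(\alpha B)$ by (5.2). So a maximal $B^{-1}$-separated subset $\Xi$ of $\{\Psi\ge1/2\}$ has $O(1/\alpha)$ elements.

Dirichlet's theorem gives an integer $1\le P\le\exp(L^{0.4})$ with $\operatorname{dist}(P\xi,\mathbb Z)\le L^{-10}$ for all $\xi\in\Xi$. Hence $|e(P\xi)-1|\ll L^{-10}$ whenever $\Psi(\xi)\ge1/2$.

Put $j=\lceil\log^2L\rceil$ and $h=\bar w^{*j}$. Condition on the $j$ blocks, and apply Cauchy–Schwarz and Plancherel:
$$\|h-h(\cdot+P)\|^2\le(j+1)B\int\Psi(\xi)^j|e(P\xi)-1|^2d\xi\ll\frac j\alpha(L^{-20}+2^{-j}).$$
Thus $\|h-h(\cdot+P)\|\le L^{-8}$.

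Let $n=2\lceil L^7\rceil$, and let $U$ be the uniform probability measure on $\{0,P,\dots,(n-1)P\}$. With $h_0=\min_{0\le i<n}h(\cdot+iP)$, we have
$$h=U*h_0+h_1,\qquad h_1\ge0,\qquad\|h_1\|\le nL^{-8}\ll1/L.$$
Put $r=\lceil L^{0.6}\rceil$. The binomial expansion gives
$$h^{*2r}=U^{*r}*h_2+h_3,\qquad h_2\ge0,\quad\|h_2\|\le1,\quad\|h_3\|\le(4\|h_1\|)^r\le e^{-r}.\tag{5.3}$$

*Step 2: positivity modulo $P$.* Fix $\eta>0$ and $v_1$ with
$$v<v_1<v_2:=(1-6\eta)\kappa'^3/48.$$
Put $k=\lfloor(1-2\eta)M\rfloor$. Choose independent blocks $I_1,\dots,I_k$, now of length $P$, and put $\alpha_i=\min(a(I_i),\alpha/\eta)$.

By (5.2), $\mathbb E\alpha_i^{-1}\le(1+\eta)/\alpha$. Jensen's inequality then gives $\mathbb E\alpha_i^2\ge(1-2\eta)\alpha^2$. By Hoeffding's inequality, outside an event of probability $e^{-cL^{2/3}}$,
$$\frac1{12}\sum_i\alpha_i^2\ge\frac{(1-3\eta)k\alpha^2}{12}\ge v_2.$$

Fix blocks with this property. Let $\rho=p_{I_1}*\dots*p_{I_k}$ and $H=(K1_{[0,L^5]})*\rho$. Scaling by $1/P$ and reducing modulo $1$ turns $p_{I_i}$ into a density bounded by $1/\alpha_i$. So Lemma 7 gives
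$$P\sum_m\rho(u+mP)=(\vartheta_{v_1}*\omega)(qu/P)+o(1).$$
Fix $u$ and put $a_m=PH(u+mP)$. By (2.2), (2.4), (4.1) and Lemma 3(a),
$$\sum_ma_m=(W_{f_z,2\pi q/P,v_1}*\omega)(qu/P)+o(1)\ge c>0,\qquad\sum_m|a_m|\ll1.\tag{5.4}$$
The sequence $(a_m)$ is supported in an interval $\mathcal I$ of length at most $2L^5$.

*Step 3: positivity on the line.* Let $b(i)$ be the mass of $U^{*r}$ at $iP$. This sequence is symmetric and log-concave, being a convolution of such sequences. For $0\le i<n$ it equals $n^{-r}\binom{i+r-1}{r-1}$. Hence consecutive terms have ratio $1+O(r/n)$ throughout
$$\mathcal R=[n/2,\ r(n-1)-n/2].$$
Since $rL^5/n\to0$, (5.4) shows that $\sum_ma_mb(i-m)\ge0$ whenever $i-\mathcal I\subset\mathcal R$.

For every other $i$, all of $i-\mathcal I$ lies within $2L^5$ of the complement of $\mathcal R$. That region has $b$-mass at most $2(2/3)^r$, because a sum of $r$ nonnegative terms is at most $n/2+2L^5$ only if each term is. Summing over $i$ and integrating over $u\in[0,P)$ gives
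$$\|(H*U^{*r})^-\|\ll(2/3)^r.$$

Now average over the blocks and use (4.1) and (5.3). For every $N\ge k+2rj$, we obtain
$$\|(K*\bar w^{*N})^-\|\ll(2/3)^r.$$
Finally, $e^{-M}e^{*w}=\mathbb E\,\bar w^{*N}$, where $N$ is Poisson with mean $M$. Since $rj=o(M)$, we have $\mathbb P(N<k+2rj)\le e^{-cL^{2/3}}$. The proposition follows. ∎

## 6. A Harnack inequality for convolutions

We use the following result.

**Lev's theorem** [Le, Corollary 1]. *Let $k,l\ge1$ and $n\ge3$ be integers. Let $A_1,\dots,A_k\subset[0,l]$ be sets of at least $n$ integers each, none contained in an arithmetic progression of difference greater than $1$. If $k\ge2\lceil(l-1)/(n-2)\rceil$, then $A_1+\dots+A_k$ contains a block of consecutive integers of length $k(n-1)$.*

We first deduce a continuous version.

**Lemma 9.** *Let $a>0$ be small and $r=\lceil200/a\rceil$. If $A_1,\dots,A_r\subset[0,1]$ have measure at least $a$, then $1_{A_1}*\dots*1_{A_r}\ge a^{O(r)}$ on an interval of length $44$.*

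*Proof.* The periodic function $R_{i,T}(y)=T^{-1}\sum_n1_{A_i}(y+n/T)$ has mean $|A_i|$ and variance $\sum_{m\ne0}|\hat1_{A_i}(mT)|^2$. By Plancherel, the average of this variance over $T\in[T_0,2T_0]$ is $O(1/T_0)$.

Put $Q=\lceil4/a\rceil$. We can therefore choose a real $N\in[a^{-9},2a^{-9}]$ for which the variances of $R_{i,N/q}$, over all $i\le r$ and $q\le Q$, sum to $O(a^6)$.

Call a class $y$ modulo $1/N$ *regular* if $R_{i,N/q}(y+b/N)\ge a/2$ for all $i\le r$, $q\le Q$ and $b\in\mathbb Z$. By Chebyshev's inequality, the irregular classes have proportion $O(a^3)$.

For regular $y$, the set $\{n:y+n/N\in A_i\}$ has at least $aN/2$ elements and diameter at most $N$. It meets every class modulo each $q\le Q$, and it is too large to lie in a progression of difference exceeding $Q$.

Put $k=r-1$. If $y_1,\dots,y_k$ are regular, Lev's theorem gives an integer $0\le s<r$ with the following property. Every $u\in[s,s+90]$ congruent to $\sum y_i$ modulo $1/N$ is a sum of points $u_i\in A_i$ with $u_i\equiv y_i$.

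Let $\beta=1_{A_1}*\dots*1_{A_k}$. Then $\beta(u)$ is the integral of the number of such representations over $(y_1,\dots,y_{k-1})\in[0,1/N)^{k-1}$, where $y_k\equiv u-\sum_{i<k}y_i$. For each class of $u$, at least half of these tuples are entirely regular. So for each class there is an $s$ such that $\beta\ge N^{1-k}/(2r)$ at all points of that class in $[s,s+90]$.

One value of $s$ works for a set $\Omega$ of classes of proportion at least $1/r$. For any $u\in[s+1,s+90]$, the set of $y\in A_r$ with $u-y\in\Omega$ has measure at least $(a/2)(1/r-O(a^3))$. Hence $(\beta*1_{A_r})(u)\ge a^{O(r)}$. ∎

**Proposition 10.** *Let $\sqrt L\le j\le L^2$, and let $w_1,\dots,w_j:[0,1]\to[0,1]$ be measurable. Let $H$ be a real integrable function supported in $[0,1]$, with $\|H^-\|\le\exp(-L^{0.4})\|H^+\|$. Then*
$$\|(H*w_1*\dots*w_j)^-\|\le2L^{-0.35j}\|H^-\|.$$

What matters about the exponent is that $0.35>1/3$.

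*Proof.* Put $\beta=w_1*\dots*w_j$. Let $\mathcal E$ be the set of $u$ for which $\int_{-\infty}^u\beta$ or $\int_u^\infty\beta$ is less than $L^{-0.35j}$. Then $\int_{\mathcal E}\beta\le2L^{-0.35j}$. We shall prove that
$$\beta(u')\ge\exp(-L^{0.4})\beta(u)\qquad(u\notin\mathcal E,\ |u'-u|\le1).\tag{6.1}$$
This implies $H^-*(\beta1_{\mathcal E^c})\le H^+*\beta$ pointwise. Hence $(H*\beta)^-\le H^-*(\beta1_{\mathcal E})$, which gives the proposition.

*Tilting.* We use Cramér's change of measure. Fix $u\notin\mathcal E$. The function $\tau\mapsto\int\beta(y)e^{\tau(y-u)}dy$ is at least $L^{-0.35j}$ and tends to infinity as $|\tau|\to\infty$. Let $\tau$ minimise it.

Let $Y_i$ be independent, with densities proportional to $w_i(y)e^{\tau y}$ and with means $m_i$. Minimality gives $\sum m_i=u$. Write these densities as
$$p_i(y)=w_i(y)e^{\tau(y-m_i)}/Z_i.$$
Then $\prod Z_i\ge L^{-0.35j}$, and $\sum Y_i$ has density
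$$\rho(y)=\beta(y)e^{\tau(y-u)}\Big/\prod_iZ_i.\tag{6.2}$$
The same $\tau$ minimises the convex function $\tau'\mapsto\int w_i(y)e^{\tau'(y-m_i)}dy$, so $Z_i\le\int w_i\le1$. It follows that at least $j/36$ indices satisfy $Z_i\ge L^{-0.36}$. Call these indices *good*.

*Good variables are spread out.* For good $i$, put $d_i=\mathbb E|Y_i-m_i|$ and
$$A_i=\{y\in[0,1]:\ |y-m_i|\le100d_i,\ \ p_i(y)\ge1/100\}.$$
Then $\mathbb P(Y_i\in A_i)\ge0.98$. Gibbs' inequality, with comparison density $\frac12(1_{A_i}/|A_i|+1_{[0,1]})$, gives
$$\log Z_i\le\mathbb E\log\frac1{p_i(Y_i)}\le\log2+0.98\log|A_i|.$$
Hence $|A_i|\ge a:=L^{-0.37}$, and so $d_i\ge a/200$.

Integrating on the side of $m_i$ where the exponential decays gives $d_i/2\le1/(Z_i\tau^2)$ if $\tau\ne0$. Therefore
$$|\tau|\le20/a,\qquad\rho(u)\le\|p_i\|_\infty\le e^{O(1/a)}.\tag{6.3}$$
Also, since $\mathbb E(Y_i-m_i)^\pm=d_i/2$ and $|Y_i-m_i|\le1$, for each choice of sign we have
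$$\mathbb P\big(\pm(Y_i-m_i)\ge d_i/4\big)\ge d_i/4\ge a/800.\tag{6.4}$$

*A lower bound near the mean.* Put $r=\lceil200/a\rceil$, so that $401r\le j/36$. We split $\sum(Y_i-m_i)$ into three independent sums.

Let $\Sigma_1$ use the $r$ good indices with the smallest $d_i$, and let $d$ be the largest of those values. By Lemma 9, the density of $\Sigma_1$ is at least $a^{O(r)}$ on an interval $[y_0-22,y_0+22]$ with $|y_0|\le100rd$.

Let $\Sigma_2$ use $400r$ further good indices, all of which have $d_i\ge d$. Reveal its terms one at a time, and require each to step in the direction of $-y_0$ by at least $d/4$. Each step has size at most $1$. So the distance to $-y_0$ falls by at least $d/4$ per step until it is at most $1$, and then it stays at most $1$. By (6.4),
$$\mathbb P(|\Sigma_2+y_0|\le1)\ge(a/800)^{400r}.$$

Let $\Sigma_3$ use the remaining indices, and let $\sigma^2\le j$ be its variance. Then $\mathbb P(|\Sigma_3|\le20)\ge j^{-1/2}$. For $\sigma\le10$ this follows from Chebyshev's inequality. For $\sigma>10$ it follows from the Berry–Esseen theorem, which bounds the error in the normal approximation to the distribution function by $1/\sigma$.

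Combining the three sums gives $\rho(u')\ge a^{O(r)}j^{-1/2}$ for $|u'-u|\le1$. With (6.2) and (6.3), this yields
$$\beta(u')\ge\exp\big(-O(L^{0.37}\log L)\big)\beta(u),$$
which proves (6.1). ∎

## 7. Proof of Proposition 6

*Replacing the primes by a density.* Comparing Euler products shows that, on $(-\infty,X]$,
$$\ell_f=G_{f_z}\,K*e^{*\sigma},\qquad\sigma=\sum_{z<p\le x}\sum_{m\ge1}\frac{f(p)^m-(-1)^m}{mp^m}\Delta_{m\log p}.$$
The terms with $m\ge2$ have total variation $O(1/z)$.

Divide $(L^3,X]$ into intervals $I$ of length between $X^{-6}/2$ and $X^{-6}$. By the prime number theorem, there are constants $h_I\in[0,2]$ with
$$\int_I\frac{h_I}u\,du=\sum_{\log p\in I}\frac{1+f(p)}p+O(e^{-cL^{3/2}}).$$
Put $w(u)=h_I/u$ on each $I$, and $w=0$ elsewhere. By (2.2),
$$\|K*(\sigma-w)\|\ll LX^{-3}+X^7e^{-cL^{3/2}}+1/z.$$
Both $\sigma$ and $w$ have norm at most $2L$, and
$$e^{*\sigma}-e^{*w}=(\sigma-w)*\int_0^1e^{*(s\sigma+(1-s)w)}ds.$$
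Hence $\|K*(e^{*\sigma}-e^{*w})\|\le X^2\|K*(\sigma-w)\|=o(1)$. Also $G_{f_z}\le L^{O(1)}$ by (2.3). By Lemma 4, it now suffices to prove
$$\|(K*e^{*w})^-\|\le\exp\big(M+O(L^{0.65})\big).\tag{7.1}$$

*Splitting the density.* The mass of $w$ below $e^{\sqrt L}$ is at most $2\sqrt L$. If its mass above $e^{\sqrt L}$ is at most $M$, then (7.1) follows from $\|K\|\ll1$.

Otherwise, choose $Y$ so that $w'=w1_{[e^{\sqrt L},Y]}$ has mass exactly $M$. Put $B=2L^2Y$ and $w''=w1_{[B,\infty)}$. The remainder $w-w'-w''$ is nonnegative and has mass at most $3\sqrt L$. Convolving with its exponential costs a factor of at most $e^{3\sqrt L}$, so we may omit it.

Let $H$ be the restriction of $K*e^{*w'}$ to $[0,B]$. By (4.1),
$$\|K*e^{*w'}-H\|\ll e^{M-L^2/3}+\sum_{k>L^2}\frac{M^k}{k!}\ll e^{-L^2/4}.$$
This error is still $o(1)$ after convolution with $e^{*w''}$.

Since $\int K*e^{*w'}=e^M$, we have $\|H^+\|\ge e^M/2$. Proposition 8 gives $\|H^-\|\le e^{M-\sqrt L}$. So after rescaling by $B$, the function $H$ satisfies the hypothesis of Proposition 10.

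*The large primes.* Since $w''(u)\le2/u$, we can write
$$w''(u)=\sum_{1\le i\le X/B}\frac2i\cdot\frac1B\,w_i\Big(\frac uB-i\Big),\qquad w_i:[0,1]\to[0,1].$$
The coefficients $2/i$ sum to at most $2L$. Expand $(w'')^{*j}$ and apply Proposition 10 to each term. For $\sqrt L\le j\le L^2$, this gives
$$\|(H*(w'')^{*j})^-\|\le2e^M(2L)^jL^{-0.35j}=2e^M(2L^{0.65})^j.$$
For all other $j$ we use the trivial bound $e^M(2L)^j$. Therefore
$$\|(H*e^{*w''})^-\|\le e^M\Big(\sum_{j<\sqrt L}\frac{(2L)^j}{j!}+2\exp(2L^{0.65})+\sum_{j>L^2}\frac{(2L)^j}{j!}\Big)\le\exp\big(M+O(L^{0.65})\big).$$
This proves (7.1). Proposition 6, and with it Theorems 1 and 2, follow. ∎
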